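\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ds}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}

\begin{document}

\title[Transformerless synthesis of linear size]{Rational positive real functions: long resolvent representations of linear size and synthesis without transformers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every rational positive real function is the Schur complement of a block of a pencil $A_1+sA_2+s^{-1}A_3$ with real positive semidefinite coefficients. By the Bott--Duffin theorem, the coefficients can be taken to be Laplacian matrices of graphs; that is, the function is the admittance of a network of resistors, capacitors, and inductors with no ideal transformers. The size of the Bott--Duffin network grows exponentially with the degree. We prove that every positive real function of degree $n$ is the admittance of such a network with at most $C_*(n+1)$ elements, where $C_*$ is an absolute constant. This order of growth is the least possible. Thus ideal transformers save at most a constant factor in the synthesis of one-ports.
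\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 1931, O. Brune \cite{Br} identified the admittances of passive electrical one-ports with the \emph{positive real functions}, i.e., the nonzero real rational functions $Y$ which are holomorphic and satisfy $\Re Y(s)\ge0$ for $\Re s>0$. His synthesis, like that of Darlington \cite{D}, uses a number of elements proportional to the McMillan degree of $Y$. Some of these elements are ideal transformers.

In this paper a \emph{network} has no transformers. It is a finite connected graph with two terminal vertices, in which every edge $e$ carries a function $y_e(s)$ that is a positive multiple of $1$, $s$, or $1/s$ (a resistor, a capacitor, or an inductor). Its \emph{admittance} is the rational function
\begin{equation}\label{eq:adm}
Y(s)=\min\sum_e y_e(s)(x_{e^+}-x_{e^-})^2,\qquad s>0.
\end{equation}
Here $e^\pm$ are the ends of $e$, and the minimum is over real potentials $x$ which differ by $1$ at the terminals.

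The role of transformers is seen most clearly in Bessmertny\u{\i}'s long resolvent representation \cite{Bes},
\begin{equation}\label{eq:long}
f(z)=A_{11}(z)-A_{12}(z)A_{22}(z)^{-1}A_{21}(z),\qquad A(z)=z_1A_1+\cdots+z_dA_d .
\end{equation}
The scalar functions \eqref{eq:long} with real positive semidefinite $A_k$ form the class $\R\mathcal{B}_d^{1\times1}$, which Ball and Kaliuzhnyi-Verbovetskyi \cite{BKV} characterized by means of Agler decompositions. Arbitrary positive semidefinite coefficients correspond to circuits with transformers. For a network with one terminal grounded, \eqref{eq:adm} gives $Y(s)=f(1,s,1/s)$, where $A_1,A_2,A_3$ are the grounded Laplacian matrices of the three kinds of edges. This restriction on the coefficients does not restrict $Y$.

\begin{thm}[\cite{BD}]\label{thm:BD}
Every positive real function is the admittance of a network whose number of edges is bounded in terms of the degree of the function.
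\end{thm}

Each step of the Bott--Duffin procedure replaces one function by two, so its bound is exponential in the degree. The variants of Reza, Pantell, Fialkow, and Gerst save one element per step (see \cite{H}), and Miyata's method \cite{M} is economical only for special functions. The question of how many elements are really needed was revived by Kalman \cite{K}. Hughes and Smith \cite{HS} and Hughes \cite{H} showed that the classical networks cannot be shortened for certain functions of degree two. For general degree, the bounds that we have found in the literature are exponential.

In the present paper, we determine the true order of growth.

\begin{thm}\label{thm:main}
There is an absolute constant $C_*$ such that, for a nonzero real rational function $Y$ of degree $n$, the following statements are equivalent:
\begin{itemize}
\item[(0)] $Y$ is positive real.
\item[(1)] $Y(s)=f(1,s,1/s)$ for some $f\in\R\mathcal{B}_3^{1\times1}$.
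\item[(2)] $Y$ is the admittance of a network with at most $C_*(n+1)$ edges.
\end{itemize}
\end{thm}

The implications (2)$\Rightarrow$(1)$\Rightarrow$(0) are immediate. The degree of an admittance does not exceed the number of capacitors and inductors (see \cite{H}), so the bound in (2) is optimal up to the value of $C_*$. Since $1/Y$ is positive real of the same degree, the theorem also holds for impedances.

The proof of (0)$\Rightarrow$(2) starts from Darlington's circuit, in which resonators of all frequencies meet at one node. We replace this node by a chain of nodes, each tuned to one frequency and only weakly coupled to the rest of the circuit. The potentials of the new nodes can be rescaled independently. We choose the scales so that the circuit can be rewritten with sparse diagonally dominant matrices, and such matrices need no transformers.

Section \ref{sec:forms} contains the elementary network constructions, and Section \ref{sec:weights} treats positive real functions with a prescribed real part. The chain is constructed in Section \ref{sec:chain}, and the scales are chosen in Section \ref{sec:proof}. Several of our tools are classical: Darlington's representation with a surplus factor \cite{D}, Miyata's idea of splitting the real part \cite{M}, Butterworth functions, and Gaussian quadrature for Laurent polynomials \cite{JTW}.

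Throughout, $C$ denotes an absolute constant, which may change from line to line.

\section{Networks and quadratic forms}\label{sec:forms}

We first note that a bound on the number of edges survives passage to a limit.

\begin{lem}\label{lem:limit}
Suppose that admittances of networks with at most $N$ edges converge, at every $s>0$, to a positive real function $Y$. Then $Y$ is the admittance of a network with at most $N$ edges.
\end{lem}
\begin{proof}
Along a subsequence, the graph and the kinds of its edges are fixed, and the coefficients of the edges converge in $[0,\infty]$. Delete the edges with limit $0$ and contract those with limit $\infty$. The minimizers in \eqref{eq:adm} can be taken with values in $[0,1]$. A limit of them is a potential on the new network, whose admittance is therefore at most $Y(s)$. Using a minimizer for the new network as a trial potential gives the opposite inequality.
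\end{proof}

We consider quadratic forms in real variables, with coefficients depending on $s>0$. One variable, $v$, is the \emph{port}. A form is \emph{admissible} if it is a sum of terms $y(s)x^2$ and $y(s)(x\pm x')^2$, where $x,x'$ are variables and each $y$ is the admittance of a network. Its \emph{size} is the total number of edges in these networks. The next lemma is the familiar passage to a balanced circuit; compare \cite{G}.

\begin{lem}\label{lem:double}
If $Y(s)v^2\not\equiv0$ is the minimum of an admissible form of size $N$ over the variables other than $v$, then $Y$ is the admittance of a network with at most $2N$ edges.
\end{lem}
\begin{proof}
Take two vertices $x_\pm$ for each variable $x$, and one more vertex $o$. For the terms $yx^2$, $y(x-x')^2$, and $y(x+x')^2$, join $x_\pm$ to $o$, to $x'_\pm$, and to $x'_\mp$, respectively, by networks of admittance $2y$. Give the terminals $v_\pm$ the potentials $\pm\frac12$. By symmetry and convexity, some minimizer is odd under the exchange of $+$ and $-$. Its energy is $Y(s)$.
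\end{proof}

For a real linear form $f=\sum_xf_xx$, put $\|f\|=\sum_x|f_x|$. A \emph{mode} of frequency $\om>0$ is a form $r_\om f^2$, where
$$r_\om(s)=\frac{s\om}{s^2+\om^2}.$$
We will use the identity
\begin{equation}\label{eq:series}
r_\om(f+g)^2=\min_{z}\Big[\frac s\om(z-f)^2+\frac\om s(z+g)^2\Big].
\end{equation}

A form is \emph{realized at the cost $y_x$ at each variable $x$} if, after $\sum_xy_xx^2$ is added, it is the minimum over new variables of an admissible form. A constant diagonally dominant form, multiplied by $s$ or $1/s$, is admissible. In the row $x$ of the matrix of $f^2$, the sum of the absolute values of the off-diagonal entries exceeds the diagonal entry by
\begin{equation}\label{eq:deficit}
|f_x|\,(\|f\|-2|f_x|).
\end{equation}
We call this the \emph{deficit} of the row. Deficits are subadditive. In the next two lemmas, the size of the resulting form is bounded in terms of the number of variables.

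\begin{lem}\label{lem:one}
Let $\rho>0$ and $\|f\|\le\rho$. Let $g=0$ or $g=\pm\rho u$, where $u$ is a variable not occurring in $f$. Then $r_\om(f+g)^2$ is realized at the cost
$$|f_x|\,(\rho+\|f\|-2|f_x|)\,\frac s\om\ \le\ 2\rho|f_x|\,\frac s\om$$
at each $x$. In particular, there is no cost at $u$. The same holds with $\om/s$ in place of $s/\om$.
\end{lem}
\begin{proof}
Put $z=\rho\hat x$ in \eqref{eq:series}. The second term is admissible. Apply \eqref{eq:deficit} to the first term; the row $\hat x$ has no positive deficit. For the last statement, exchange $s/\om$ and $\om/s$.
\end{proof}

No cost can be paid at the port. So a mode whose port coefficient is small has to be realized together with a mode whose port coefficient is large.

\begin{lem}\label{lem:two}
Let $g=0$ or $g=\pm\rho u$, where $u\ne v$, and let $f,h$ be linear forms not containing $u$ or $v$. Suppose that $\alpha\ne0$ and
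$$|\alpha|+\|f\|\le\frac\rho4,\qquad \|h\|\le\frac{|\beta|}4,\qquad \beta^2=8|\alpha|\rho\max\Big(\frac\Omega\om,\frac\om\Omega\Big).$$
If $\om\le\Omega$, then $r_\om(\alpha v+f+g)^2+r_\Omega(\beta v+h)^2$ is realized at the cost
$$2\rho|f_x|\frac s\om+2|\beta h_x|\frac s\Omega+2|\alpha g_x|\frac{s\om}{\Omega^2}$$
at each $x$. If $\om\ge\Omega$, the same holds with the three fractions inverted.
\end{lem}
\begin{proof}
Inverting $s$, $\om$, and $\Omega$ if necessary, we assume that $\om\le\Omega$. By \eqref{eq:series}, the form is the minimum over $z_1,z_2$ of
$$\frac s\om(z_1+f+g)^2+\frac s\Omega(z_2+h)^2+\frac\om s(z_1-\alpha v)^2+\frac\Omega s(z_2-\beta v)^2.$$
Put $\eps=\alpha\om/(\beta\Omega)$, $z_1=\alpha\hat y+\rho\hat x-g$, and $z_2=\beta\hat y-\eps(\rho\hat x-g)$. The last two terms become the admissible form
$$\frac{\om\alpha^2+\Omega\beta^2}{s}(\hat y-v)^2+\frac{\om+\Omega\eps^2}{s}(\rho\hat x-g)^2.$$
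The first two become $s$ times
$$\frac1\om(\rho\hat x+\alpha\hat y+f)^2+\frac1\Omega(\beta\hat y-\eps\rho\hat x+\eps g+h)^2 .$$
Here $|\eps|\rho\le|\beta|/8$. The deficit of the row $\hat x$ is at most $(-\frac34\rho^2+2|\alpha|\rho)/\om\le0$. That of the row $\hat y$ is at most $2|\alpha|\rho/\om-\beta^2/(2\Omega)\le0$. The other rows give the stated costs.
\end{proof}

\section{Positive real functions with a prescribed real part}\label{sec:weights}

We always write $\om=e^t$, and we put $\av F=\frac2\pi\int_\R F(\om)\,dt$. A \emph{weight} is a nonzero even rational function $\sigma(\om)$ which is finite and nonnegative for $\om>0$. For a bounded weight, Poisson's formula shows that
$$\cY[\sigma](s)=\av{r_\om(s)\,\sigma}$$
is the positive real function with no poles on $i\R\cup\{\infty\}$ whose real part at $i\om$ is $\sigma(\om)$. Its degree is at most that of $\sigma$. Any positive real function $Y$ is the sum of $\cY[\Re Y(i\om)]$ and of its principal parts on $i\R\cup\{\infty\}$, which are positive multiples of $s$, $1/s$, and functions $r_\om$. Since
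$$r_\om(s)=\frac\om s-\frac{\om^3}{s^3}+\cdots\quad(s>\om),\qquad r_\om(s)=\frac s\om-\frac{s^3}{\om^3}+\cdots\quad(s<\om),$$
the coefficients of the expansions of $\int r_\om\,d\nu$ at $\infty$ and at $0$ are, up to sign, the odd moments $\int\om^{\pm j}d\nu$.

Let $\cL_j$ be the real span of $\om^{-j},\om^{-j+2},\ldots,\om^j$. Fix $R\ge2$ and a weight $\sigma$ vanishing to order greater than $4R+5$ at $0$ and at $\infty$. Gaussian quadrature in the variable $\om^2$, for the measure $\om^{-4R-1}\sigma\,dt$, gives nodes $0<\om_{-R}<\cdots<\om_R$ and numbers $w_i>0$ with
\begin{equation}\label{eq:gauss}
\av{F\sigma}=\sum_iw_iF(\om_i),\qquad F\in\cL_{4R+1}.
\end{equation}
Let $\Pi$ be a nonzero multiple of $\prod_i(\om/\om_i-\om_i/\om)$, and put
$$\mu_j=\av{\om^j\Pi^2\sigma},\qquad \kappa_i=\tfrac12w_i\om_i\Pi'(\om_i).$$

\begin{lem}\label{lem:gauss}
There is a function $W$, zero or positive real, of degree at most $\deg\sigma$, such that for every $p\in\cL_{2R}$
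\begin{equation}\label{eq:modes}
\av{r_\om p^2\sigma}=\min_u\Big[\sum_iw_ir_{\om_i}\Big(p(\om_i)+\frac u{\kappa_i}\Big)^2+\Big(\frac s{\mu_1}+\frac1{\mu_{-1}s}+W\Big)u^2\Big].
\end{equation}
Moreover, $\sum_iw_ir_{\om_i}p(\om_i)/\kappa_i=ip(is)/\Pi(is)$, and
\begin{equation}\label{eq:coupling}
\sum_i\frac{w_i}{\kappa_i^2}\,\om_i^{\pm1}\le\frac{\mu_{\pm3}}{\mu_{\pm1}^2}-\frac1{\mu_{\mp1}}.
\end{equation}
\end{lem}
\begin{proof}
The formula for $ip(is)/\Pi(is)$ is its partial fraction expansion. If $F\in\cL_{4R+2}$, then $r_\om(s)(F(\om)-F(is))$ belongs to $\cL_{4R+1}$. Hence the error of the quadrature on $r_\om F$ is $F(is)$ times its error on $r_\om$. Taking $F=p^2$ and $F=\Pi^2$, we get
$$\av{r_\om p^2\sigma}=\sum_iw_ip(\om_i)^2r_{\om_i}-\Big(\sum_i\frac{w_ip(\om_i)}{\kappa_i}r_{\om_i}\Big)^2Z,\qquad Z=\cY[\Pi^2\sigma].$$
The left-hand side has no poles on the imaginary axis. So, taking $p=1$, we see that $1/Z$ has the principal parts $w_ir_{\om_i}/\kappa_i^2$. It also has the principal parts $s/\mu_1$ and $1/(\mu_{-1}s)$. Let $W$ be the rest of $1/Z$. Then \eqref{eq:modes} holds, and \eqref{eq:coupling} follows from the second terms of the expansions of $1/Z$ at $\infty$ and $0$.
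\end{proof}

Since $W$ does not depend on $p$, the coefficients of $p$ may be linear forms in other variables. We need estimates for three kinds of weights.

Let $\delta>0$ be small. We call $\sigma$ \emph{narrow at $c$} if
$$\av{(\om/c-c/\om)^2F\sigma}\le100\,\delta^2\av{F\sigma}$$
for all Laurent polynomials $F$ which are nonnegative for $\om>0$ and have exponents between $-4R-3$ and $4R+3$.

\begin{lem}\label{lem:narrow}
If $\sigma$ is narrow at $c$, then $|\log(\om_i/c)|\le C\delta$ for all $i$. If $\Pi$ is normalized by $\mu_1=c$, then $1/\mu_{-1}\ge c/2$ and $\sum_iw_i/\kappa_i^2\le C\delta^2$.
\end{lem}
\begin{proof}
Let $c=1$. By \eqref{eq:gauss}, $\om_i^2$ is the mean of $\om^2$ with respect to the measure $\Pi^2(\om/\om_i-\om_i/\om)^{-2}\om^{-1}\sigma\,dt$. Jensen's inequality gives $\om_i^2+\om_i^{-2}-2\le100\delta^2$. Next, $\mu_3+\mu_{-1}-2\le100\delta^2$ and $\mu_3\mu_{-1}\ge1$. Hence $|\mu_{-1}-1|\le C\delta$ and $\mu_3-1/\mu_{-1}\le100\delta^2$. Now use \eqref{eq:coupling}.
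\end{proof}

We say that $\sigma$ is \emph{$\eps$-close} to a function $\sigma'\ge0$ if $\av{F|\sigma-\sigma'|}\le\eps\av{F\sigma'}$ for all Laurent polynomials $F$ which are nonnegative for $\om>0$ and have exponents between $-8R$ and $8R$. In the next two lemmas, the constants implied by $\lesssim$ and $\asymp$ depend only on $R$.

\begin{lem}\label{lem:wide}
Let $b\ge2a>0$, let $\sigma_0=1$ or $\sigma_0=\om^{-2}$, and let $\sigma$ be $\frac12$-close to $\sigma_0\mathbf 1_{[a,b]}$. Then $\om_i\asymp a$ for $i<0$ and $\om_i\asymp b$ for $i>0$. Also, $\om_0\asymp\sqrt{ab}$ if $\sigma_0=1$, and $\om_0\asymp a$ otherwise. Put $\Xi_i=\min(b/\om_i,\om_i/a)$. For a suitable normalization of $\Pi$,
$$\mu_1\asymp b,\quad \mu_{-1}\asymp\frac1a,\quad w_i\lesssim\Xi_i\sigma_0(\om_i),\quad \frac{w_i}{\kappa_i^2}\lesssim\Xi_i,\quad \kappa_i^2\lesssim\sigma_0(\om_i).$$
\end{lem}
\begin{proof}
For a Laurent polynomial $f=\sum f_j\om^j$ with bounded exponents and a bounded odd integer $k$,
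\begin{equation}\label{eq:diag}
\av{f^2\om^k\mathbf 1_{[a,b]}}\asymp\sum_jf_j^2\max(a^{2j+k},b^{2j+k}).
\end{equation}
The upper bound is the Cauchy--Schwarz inequality. The lower bound follows from the equivalence of norms, applied on $[a,2a]$ and on $[b/2,b]$.

By \eqref{eq:gauss}, the $\om_i^2$ are the eigenvalues of the form $\av{\om p^2\sigma}$ relative to $\av{\om^{-1}p^2\sigma}$ on $\cL_{2R}$. So \eqref{eq:diag} and the min-max principle locate the nodes.

By Vieta's formulas, we can then normalize $\Pi$ so that the nonzero coefficient of $\om^j$ in $\Pi\sqrt{\sigma_0}$ has absolute value $\asymp b^{-j}$ for $j\ge0$ and $\asymp a^{-j}$ for $j\le0$. Now \eqref{eq:diag} gives $\mu_j\asymp b^j$ and $\mu_{-j}\asymp a^{-j}$ for $j=1,3$, and \eqref{eq:coupling} bounds $w_i/\kappa_i^2$. Formula \eqref{eq:gauss} for $F=\om^{\pm1}/\sigma_0$ bounds $w_i$. Finally, the sizes of the coefficients give $\om_i|\Pi'(\om_i)|\sqrt{\sigma_0(\om_i)}\lesssim1/\Xi_i$, which bounds $\kappa_i$.
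\end{proof}

\begin{lem}\label{lem:flat}
There is $\eps>0$, depending only on $R$, with the following property. Let $a\le\eps b$, let $\sigma$ be $\eps$-close to $\mathbf 1_{[a,b]}$, and put $\theta_i=|\kappa_0/\kappa_i|$. Then $\theta_i\le1-\eps$ for $i\ne0$, and
$$\sum_{i>0}\frac{w_i(1-\theta_i)}{\om_i}\le\frac2{3b},\quad \frac{\kappa_0^2}{\mu_1}\ge\frac1b,\qquad \sum_{i<0}w_i(1-\theta_i)\om_i\le\frac{2a}3,\quad \frac{\kappa_0^2}{\mu_{-1}}\ge a.$$
\end{lem}
\begin{proof}
By the symmetry $\om\mapsto ab/\om$, it suffices to treat $i>0$ and $\mu_1$. Put $b=1$ and consider any sequence of such weights with $\eps\to0$.

By Lemma \ref{lem:wide}, $\om_0\to0$, and $w_i\om_i\to0$ for $i<0$. So any limit of the nodes $\om_i$ and masses $\frac\pi2w_i\om_i$, $i\ge0$, integrates $1,\om^2,\ldots,\om^{4R}$ exactly over $[0,1]$. It is therefore one half of the Gauss--Legendre rule with $N=2R+1$ nodes. Let $P$ be the Legendre polynomial of degree $N$. The masses of that rule are $2/((1-\om_i^2)P'(\om_i)^2)$ \cite[\S15.3]{Sz}. With a suitable normalization, $\Pi$ tends to $P$, and in the limit
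$$\frac\pi2\mu_1=\frac1{2N+1},\qquad \frac\pi2|\kappa_i|=\frac1{(1-\om_i^2)|P'(\om_i)|}\quad(i\ge0).$$
For $\mu_1$ we use \eqref{eq:diag} to discard the negative powers in $\Pi$. For $i=0$ the mass is halved, while $\Pi'(\om_0)\to2P'(0)$.

We now use Sonin's argument. Let $S=(1-\om^2)P'^2+N(N+1)P^2$. Legendre's equation gives $S'=2\om P'^2$ and $((1-\om^2)S)'=-2N(N+1)\om P^2$. Since $\theta_i^2=(1-\om_i^2)S(\om_i)/S(0)$, we get $1-\om_i^2\le\theta_i^2<1$. Hence, in the limit,
$$\sum_{i>0}w_i(1-\theta_i)/\om_i\le\sum_{i>0}w_i\om_i\le2/\pi<2/3.$$
Also $|P'(0)|=N\binom{2R}R4^{-R}\le\sqrt N$, so that $\kappa_0^2/\mu_1\ge4/\pi>1$.
\end{proof}

The last lemma of this section cuts a weight into such pieces. Its bounds remain uniform when poles of the weight approach the real axis.

\begin{lem}\label{lem:split}
Let $\sigma$ be any weight. Let $\tau_0<\cdots<\tau_J$ be at distance at least $\eps_0$ from each other and from $\log|z|$ for all zeros and poles $z\ne0$ of $\sigma$. For $\eps>0$, there are weights $\sigma_1,\ldots,\sigma_J$ such that $\sigma_j$ is $\eps$-close to $\sigma\mathbf 1_{\{\tau_{j-1}\le t\le\tau_j\}}$ and
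$$0\le\sigma-\sum_j\sigma_j\lesssim(e^{\tau_0-t}+e^{t-\tau_J})\,\sigma.$$
Their degrees and the implied constant are bounded in terms of $\deg\sigma$, $J$, $R$, $\eps_0$, and $\eps$.
\end{lem}
\begin{proof}
Consider one of the points, and rescale $\om$ so that it is $\tau_j=0$. Write the denominator of $\sigma$ as a monomial times $N_-N_+$, where the even polynomials $N_-$ and $N_+$ have their zeros in $0<|z|<1$ and in $|z|>1$, and $N_\pm(1)=1$. Put
$$\Psi_j=\frac{N_+}{N_++\om^{2K}N_-}.$$
For $\om\le1$ we have $N_+\asymp1$ and $N_-\lesssim1$, and $\sigma N_-/\sigma(1)$ is bounded by a constant times a fixed power of $1/\om$. For $\om\ge1$ we have $N_-\gtrsim1$, and both $N_+$ and $\sigma N_+/\sigma(1)$ are bounded by a constant times a fixed power of $\om$. Thus, for large $K$,
$$(\sigma(\om)+\sigma(1))\,|\Psi_j-\mathbf 1_{\{t<0\}}|\lesssim\sigma(1)e^{-K|t|},$$
with a constant independent of $K$. Moreover, $\sigma\asymp\sigma(1)$ for $|t|\le\eps_0/2$. A test polynomial $F$ is at most a constant times $e^{8R|t|}$ times its integral over either half of this interval.

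Put $\sigma_j=\sigma\Psi_j\prod_{i<j}(1-\Psi_i)$. By these estimates, the factors with indices $j-1$ and $j$ cause a relative error $O(1/K)$ in the definition of closeness. The other factors lie in $[0,1]$ and equal $1+O(e^{-K\eps_0})$ on $[\tau_{j-1},\tau_j]$. Finally, $0\le\sigma-\sum\sigma_j\le\sigma(\Psi_0+1-\Psi_J)$.
\end{proof}

\section{A chain form of Darlington's representation}\label{sec:chain}

From now on, $\delta$ is the reciprocal of a large integer. ``Bounded'' quantities, and the constants in $\lesssim$ and $\asymp$, may depend on $\delta$ but not on the function being realized. The constants $C$ do not depend on $\delta$. We consider a function
\begin{equation}\label{eq:Y}
Y=\cY\big[\,|P_0(i\om)/Q_0(i\om)|^2\big],
\end{equation}
where $Q_0$ is a real polynomial of even degree $n$ with all its zeros in $\Re s<0$, and $P_0\ne0$ is a real odd polynomial of smaller degree.

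Let $\Theta(t)=\sum_ze^{-|t-\log|z||}$, the sum being over the zeros of $Q_0$. Since $\int\Theta=2n$, there are at most $2en$ intervals $[j,j+1]$, $j\in\mathbb Z$, on which $\max\Theta\ge1$. Let $t_1<\cdots<t_L$ be the points of $\delta\mathbb Z$ in these intervals, so that $L\lesssim n$. Put
$$t_0=-\infty,\quad t_{L+1}=+\infty,\quad c_l=e^{t_l},\quad I_l=(t_{l-1},t_l).$$
An index $l\in\{1,\ldots,L+1\}$ is \emph{short} if $I_l$ has length $\delta$, and \emph{long} otherwise. If $l$ is long, then $I_l$ has length at least $1$ and $\Theta<1$ on $I_l$. Two long indices are separated by at least $1/\delta$ short ones.

We introduce variables $\xi_l$ for $1\le l\le L$, and $u_l$ for short $l$. For $x=\xi_l$ or $x=u_l$, we write $t_x=t_l$ and $c_x=c_l$. We put $\xi_0=\xi_{L+1}=0$.

\begin{thm}\label{thm:chain}
The function \eqref{eq:Y} has a representation
\begin{multline}\label{eq:chain}
Yv^2=\min_{\xi,u}\Big[\sum_{x\ne v}y_xx^2-2\sum_{l=2}^L\gamma_l\Big(\frac s{\sqrt{c_{l-1}c_l}}+\frac{\sqrt{c_{l-1}c_l}}s\Big)\xi_{l-1}\xi_l\\
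+\sum_{l=1}^{L+1}\int_\R r_\om\,d\Sigma_l(t)\Big]
\end{multline}
with the following properties:
\begin{itemize}
\item[(a)] Each $y_x-\frac12(s/c_x+c_x/s)$ is zero or positive real of bounded degree, and $0\le\gamma_l\le\delta e^{-2(t_l-t_{l-1})}$.
\item[(b)] For short $l$, the integral is a finite sum of modes in $v,\xi_{l-1},\xi_l,u_l$. The total number of these modes is $\lesssim n$.
\item[(c)] For long $l$, $d\Sigma_l=\frac2\pi p^2\sigma\,dt$. Here $\sigma$ is a weight, $p$ is an even polynomial in $\om$ whose coefficients are linear forms in $v,\xi_{l-1},\xi_l$, and both have bounded degree. The function $p_v^2\sigma$ vanishes at $0$ and $\infty$.
\item[(d)] For $x\ne v$, the coefficients $\Sigma_l^{xx}$ of $x^2$ satisfy
$$\sum_l\int e^{21|t-t_x|}\,d\Sigma_l^{xx}\le C\delta^2.$$
\end{itemize}
\end{thm}

Let $m\equiv3\pmod4$ be sufficiently large in terms of $\delta$. Put
$$\Phi_l=\frac1{1+(\om/c_l)^{2m}},\qquad \Phi_0=0,\quad\Phi_{L+1}=1,$$
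$$\phi_l=\Phi_l-\Phi_{l-1}=\big(1-(c_{l-1}/c_l)^{2m}\big)\Phi_l(1-\Phi_{l-1}).$$
Then $\frac15\le\phi_le^{2m\ds(t,I_l)}\le1$. Define $\psi_l$ in the same way as $\phi_l$, with $m^2$ in place of $m$. A function of $s$ attached to the index $l$ is called \emph{negligible} if it is $O(s^{2m-1})$ at $0$ and $O(s^{1-2m})$ at $\infty$. The first condition is omitted for $l=1$, and the second for $l=L+1$.

The proof of Theorem \ref{thm:chain} rests on the following subdivision of Darlington's lossless two-port.

\begin{lem}\label{lem:darl}
There are finite sums of modes $y_{11}^lv^2+2y_{12}^lvw+y_{22}^lw^2$, $1\le l\le L+1$, such that
\begin{equation}\label{eq:darl}
Yv^2=\min_w\Big[w^2+\sum_l(y_{11}^lv^2+2y_{12}^lvw+y_{22}^lw^2)\Big]
\end{equation}
and the functions $y_{12}^l$ and $y_{22}^l+\cY[\psi_l]-2\cY[\phi_l]$ are negligible. The total number of modes is $\lesssim n$, and for each long $l$ their number is bounded.
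\end{lem}
\begin{proof}
Below, the \emph{moments} for the index $l$ are those of odd orders $j$ with $|j|\le2m-3$. We take only $j>0$ if $l=1$, and only $j<0$ if $l=L+1$.

\emph{Step 1: a partition of unity.} Put $\chi_l=2\phi_l-\psi_l$, so that $\sum\chi_l=1$. For $z\ge0$ we have $(1+z)/(1+z^m)\le\min(2-1/m,\,1+z)$. One of the numbers $(\om/c_l)^{2m}$ and $(c_{l-1}/\om)^{2m}$ is at most $e^{-m\delta}$. Hence $\psi_l/\phi_l\le(2-1/m)/(1-e^{-m\delta})$, and $\phi_l/(2m)\le\chi_l\le2\phi_l$.

We modify the $\chi_l$, keeping their sum, their moments, and their nonnegativity, so that
\begin{equation}\label{eq:steep}
\chi_l\lesssim\phi_l^2\quad(l\text{ long}),\qquad \chi_l\asymp\phi_l\quad(l\text{ short}).
\end{equation}
For long $l\le L$ and large $\Lambda$, transfer from $\chi_l$ to $\chi_{l+1}$ the function
$$\chi_l(\om)\big(1-\Phi_l(\om/\Lambda)\big)-f(\om/c_l)\,(\om/c_l+c_l/\om)^{-6m}.$$
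Here $f$, in the span of $\om^{j+1}$ with $j$ odd and $|j|\le2m-3$, is chosen so that the moments of all these orders vanish. This linear system has a fixed positive definite matrix, and its right-hand side tends to $0$ uniformly as $\Lambda\to\infty$. So the second term is $o(1)e^{-4m|t-t_l|}$. For long $l\ge2$, make the symmetric transfer to $\chi_{l-1}$. Apart from the small terms, $\chi_l$ gets multiplied by $\Phi_l(\om/\Lambda)-\Phi_{l-1}(\Lambda\om)$, which lies between $\phi_l$ and $5\Lambda^{2m}\phi_l$. Thus a large bounded $\Lambda$ works.

\emph{Step 2: Darlington's representation.} Choose a real polynomial $S$, with zeros in $\Re s<0$, such that $|S(i\om)|^2$ is a common denominator of the $\chi_l$. It needs only a bounded number of zeros $z$ for each $l\le L$, with $|z|\asymp c_l$. Put
$$P=P_0(s)S(s)S(-s),\qquad Q=Q_0S^2=Q_e+Q_o,$$
where $Q_e$ is even and $Q_o$ is odd. By the Hermite--Biehler theorem, $Q_e$ has simple zeros $\pm i\om_1,\ldots,\pm i\om_N$, with $N\lesssim n$, and
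$$y_{22}:=\frac{Q_o}{Q_e}=\sum_ib_i^2r_{\om_i},\qquad y_{12}:=\frac P{Q_e}=\sum_ia_ib_ir_{\om_i},$$
where $b_i>0$ and $a_i\in\R$. Let $y_{11}=\sum_ia_i^2r_{\om_i}$. The function $y_{11}-y_{12}^2/(1+y_{22})$ has no poles in the closed right half-plane or at $\infty$, and its real part on the axis is $|P/Q|^2=|P_0/Q_0|^2$. So it equals $Y$.

Both $y_{12}$ and $1-y_{22}$ vanish at the zeros $\zeta$ of $S(-s)$, with at least their multiplicities. Expanding $\om^{j-1}\chi_l$ in partial fractions $(\om^2+\zeta^2)^{-k}$, we find that $\theta_{li}=\chi_l(\om_i)$ solves the system
\begin{equation}\label{eq:LP}
\begin{gathered}
\theta_{li}\ge0,\qquad \sum_l\theta_{li}=1,\\
\sum_i\theta_{li}b_i^2\om_i^j=\av{\om^j(2\phi_l-\psi_l)},\qquad \sum_i\theta_{li}a_ib_i\om_i^j=0,
\end{gathered}
\end{equation}
where $j$ runs over the orders of the moments. For any solution of \eqref{eq:LP}, the forms $\sum_i\theta_{li}r_{\om_i}(a_iv+b_iw)^2$ have all the required properties except perhaps the bounds on the number of modes.

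\emph{Step 3: a sparse solution.} Let $l$ be long. By the choice of the points $t_l$, we have $\sum_ze^{-\ds(\log|z|,I_l)}\lesssim1$, where $z$ runs over the zeros of $Q$. A zero $z$ contributes at most $Ce^{-\ds(\log|z|,I)}$ to the increase of $\arg Q(i\om)$ over a $t$-interval $I$. This argument increases by $\pi$ from one $\om_i$ to the next. Hence the number of $\log\om_i$ within distance $k$ of $I_l$ is $\lesssim e^k$, and $\sum_i\phi_l(\om_i)\lesssim1$. By \eqref{eq:steep},
$$\sum_i\frac{\theta_{li}}{\theta_{l-1,i}+\theta_{li}+\theta_{l+1,i}}\lesssim1,$$
where nonexistent rows are omitted.

Vary only these rows in \eqref{eq:LP}. The denominators stay fixed, so the sum attains its minimum at an extreme point. There are at most $12m$ moment equations, so at that point at most $12m$ columns have more than one nonzero entry in these rows. Every other column with $\theta_{li}\ne0$ contributes $1$ to the sum. Thus the row $l$ has a bounded number of nonzero entries.

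Do this for every long $l$; the triples of rows are disjoint. Then fix the long rows and pass to an extreme point in the short ones. It has at most $N+4mL\lesssim n$ nonzero entries.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
\emph{Step 1: the blocks.} In \eqref{eq:darl}, write $w^2=\sum_l\cY[\psi_l]w^2$. For short $l$, the weight $\psi_l$ is narrow at $c_l$, with $R=m$. Indeed, by the Chebyshev and Markov inequalities for polynomials, a test polynomial satisfies $F\le C_\delta^me^{(4m+3)|t-t_l|}\int_{I_l}F\,dt$, with $C_\delta$ depending only on $\delta$. On the other hand, $\frac15\le\psi_le^{2m^2\ds(t,I_l)}\le1$. So the region $|t-t_l|\ge2\delta$ is insignificant for large $m$.

For short $l$, apply Lemmas \ref{lem:gauss} and \ref{lem:narrow} with $\sigma=\psi_l$ and $p=w$. This expresses $\cY[\psi_l]w^2$ through modes in $w$ and a new variable $u_l$, and a term $y_{u_l}u_l^2$ satisfying (a). In the sum of these modes, the coefficient of $wu_l$ is a multiple of $1/\Pi(is)$, hence negligible. The coefficient of $w^2$ then differs negligibly from $\cY[\psi_l]$.

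We arrive at
$$Yv^2=\min_{w,u}\Big[\sum_ly_{u_l}u_l^2+\sum_l(B_lw^2+2J_lw+K_l)\Big],$$
where $J_l$ is a linear form and $K_l$ is a quadratic form in $v$ and $u_l$. The function $B_l$ is positive real, and $J_l$ and $B_l-2\cY[\phi_l]$ are negligible. For short $l$, the $l$-th summand is a sum of modes. For long $l$, we have $B_l=y_{22}^l+\cY[\psi_l]$, $J_l=y_{12}^lv$, and $K_l=y_{11}^lv^2$.

\emph{Step 2: a telescoping correction.} Let $k=(m-1)/2$. This number is odd. Exactly $k$ of the $m$-th roots of unity $\zeta$ have $\Re\zeta>0$, and none is imaginary. Below, $\zeta$ runs over these $k$ roots. For $1\le l\le L$ put
$$E_l=\frac2{1-(s/c_l)^m},\qquad X_l=2\cY[\Phi_l]-E_l,\qquad q_l=\prod_\zeta\Big(\frac s{c_l}-\zeta^2\frac{c_l}s\Big).$$
Put also $E_0=0$, $E_{L+1}=2$, and $X_0=X_{L+1}=0$. Since $\Re E_l(i\om)=2\Phi_l(\om)$, the function $X_l$ is odd. Its poles are simple and are exactly the zeros $\pm c_l\zeta$ of the real odd function $q_l$. Define
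$$D_l=B_l-X_l+X_{l-1}.$$
Then $\sum D_l=\sum B_l$, we have $\Re D_l\ge0$ on the imaginary axis, and
\begin{equation}\label{eq:D}
D_l-(E_l-E_{l-1})\ \text{ is negligible.}
\end{equation}

We claim that $D_l$ has no zeros in $\Re s>0$. (The count that follows is of the kind used for generalized Nevanlinna functions \cite{KL}.) Let $2\le l\le L$ and $\eps>0$. The function $D_l+\eps$ has positive real part on the imaginary axis, indented to the right at the poles of $B_l$. By the argument principle, it has as many zeros as poles in $\Re s>0$, namely $2k$. By \eqref{eq:D}, $D_l$ is asymptotic to a negative multiple of $s^m$ at $0$, and to a negative multiple of $s^{-m}$ at $\infty$. So, as $\eps\to0$, exactly $k$ of these zeros tend to $0$ and the other $k$ tend to $\infty$. The claim follows from Hurwitz's theorem. For $l=1$ and $l=L+1$, there are $k$ poles, $D_1(0)=D_{L+1}(\infty)=1$, and the argument is the same.

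For long $l$, we have $\Re D_l(i\om)=\psi_l>0$ when $\om>0$. For short $l$, the function $D_l$ is odd, and each of its zeros $i\om\ne0$ is simple with $D_l'(i\om)>0$. Otherwise a further zero of $D_l+\eps$ would approach $i\om$ from the right.

\emph{Step 3: the chain.} Let $T_l$ be the sum of the principal parts of $1/(q_l^2X_l)$ at the zeros of $q_l$. It is odd and vanishes at $0$ and $\infty$. Omitting the terms with $\xi_0$ and $\xi_{L+1}$, put
$$\cE_l=K_l-\frac1{D_l}\Big(\frac{\xi_l}{q_l}-\frac{\xi_{l-1}}{q_{l-1}}-J_l\Big)^2-T_l\xi_l^2+T_{l-1}\xi_{l-1}^2 .$$
For all but finitely many $s>0$, the form $\sum\cE_l$ is stationary in $\xi$ at
$$\xi_l=q_l\sum_{j\le l}(D_jw+J_j),\qquad w=-\sum J_j\Big/\sum B_j.$$
Its value there is $\sum K_l-(\sum J_l)^2/\sum B_l=\min_w\sum(B_lw^2+2J_lw+K_l)$.

The coefficients of $\cE_l$ are holomorphic in $\Re s>0$. Indeed, at a zero of $q_l$ in that half-plane the function $q_lD_l$ is finite and nonzero, and $T_l$ cancels the pole of $-1/(q_l^2D_l)$. The zeros of $q_{l-1}$ are treated in the same way.

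For short $l$, the coefficients are odd. At a zero $i\om\ne0$ of $D_l$, the residue of $\cE_l$ is the square of a real linear form, because $D_l'>0$ and the expression in parentheses is imaginary. At a pole of $B_l$, the residue is a Schur complement of the positive semidefinite residue of $B_lw^2+2J_lw+K_l$. These principal parts are sums of modes, and their number is as in (b).

For long $l$, the poles at the $\pm i\om_i$ cancel, since the corresponding residues have rank one. The real part of $\cE_l$ on the axis is $\psi_l|D_l|^{-2}$ times the squared modulus of the expression in parentheses. Clearing denominators gives the form stated in (c).

\emph{Step 4: the behavior at $0$ and $\infty$.} By \eqref{eq:D}, $1/D_l$ has poles of order at most $m$ at $0$ and $\infty$. Since $J_l$ is negligible, all coefficients of $\cE_l$ involving $v$ or $u_l$ vanish at both points. The coefficient of $u_l^2$ has the same expansions as in $K_l$ through order $21$. So (d) for $x=u_l$ follows from Lemma \ref{lem:narrow}.

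Put $\lambda_l=(c_{l-1}/c_l)^m$. By \eqref{eq:D}, the coefficient $2/(q_{l-1}q_lD_l)$ of $\xi_{l-1}\xi_l$ has the principal parts displayed in \eqref{eq:chain}, with $\gamma_l=\sqrt{\lambda_l}/(2-2\lambda_l)$. This satisfies (a). The coefficient of $\xi_l^2$ in $\cE_l+\cE_{l+1}$ is $-q_l^{-2}(D_l^{-1}+D_{l+1}^{-1})$. Normalize $c_l=1$. Again by \eqref{eq:D}, this coefficient equals
$$\vartheta\,sG(s^{-2})+O(s^{2-m})\ \text{ at }\infty,\qquad \vartheta\,s^{-1}G(s^2)+O(s^{m-2})\ \text{ at }0,$$
where
$$\vartheta=\frac12\Big(1+\frac{\lambda_l}{1-\lambda_l}+\frac{\lambda_{l+1}}{1-\lambda_{l+1}}\Big),\qquad G(z)=\prod_\zeta(1-\zeta^2z)^{-2}=\sum_jG_jz^j.$$
So we put $y_{\xi_l}=\vartheta(s+1/s)$. The moments of orders $\pm21$ of the remaining positive measure both equal $\vartheta G_{11}$.

For $1\le j\le11$, summing a geometric progression gives
$$\sum_\zeta\zeta^{2j}=\frac{\sin(2\pi jk/m)}{\sin(2\pi j/m)}=\frac{(-1)^{j+1}}{2\cos(\pi j/m)}.$$
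Hence the coefficient of $z^j$ in $\log G$ tends to that in $\log(1+z)$ as $m\to\infty$. Therefore $G_{11}\to0$, and (d) holds for $x=\xi_l$.

Each $\cE_l$ is the sum of its principal parts on $i\R\cup\{\infty\}$ and of the Poisson integral of its real part. This gives the form in \eqref{eq:chain}. By (a), it is positive definite in the variables $\xi$ and $u$, so the stationary value found in Step 3 is a minimum.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

It remains to prove (0)$\Rightarrow$(2).

\subsection*{Step 1: reduction}
The principal parts of $Y$ on $i\R\cup\{\infty\}$ are realized in parallel with at most $n$ edges. By the Fej\'er--Riesz theorem, $\Re Y(i\om)=|F(i\om)/Q_0(i\om)|^2$ with real polynomials $F$ and $Q_0$, where $\deg F\le\deg Q_0\le n$ and the zeros of $Q_0$ lie in $\Re s<0$. On the axis, $|F|^2=|F_e|^2+|F_o|^2$, where $F_e$ and $F_o$ are the even and odd parts of $F$. So it suffices to treat even $F$ and odd $F$.

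Multiply $F/Q_0$, if necessary, by one or both of $s/(s+\eps)$ and $1/(1+\eps s)$. This produces a function of the form \eqref{eq:Y} of degree at most $n+2$, and we can let $\eps\to0$ by Lemma \ref{lem:limit}. Thus we may assume that $Y$ is given by \eqref{eq:chain}.

\subsection*{Step 2: a level function}
Take a copy $\R_l$ of the $t$-axis for each $l=1,\ldots,L+1$, and glue $\R_l$ to $\R_{l+1}$ at $t_l$. The result is a tree. Its path metric $\ds$ is at least the difference of the $t$-coordinates. Place the measure $\Sigma_l$ on $\R_l$, and the variables $\xi_l$ and $u_l$ at $t_l\in\R_l$. For $y\in\R_l$ put $\eta(y)=\Sigma_l^{vv}([y-1,y+1])$, and define
\begin{equation}\label{eq:H}
H(z)=\max_{l,\ y\in\R_l}\eta(y)\,e^{-\frac32\ds(z,y)}.
\end{equation}
The maximum is attained and is positive. The function $\log H$ is $\frac32$-Lipschitz, $\eta\le H$, and $\eta(y)=H(y)$ at every maximizer $y$.

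We mark a bounded number of points on each long line. First mark the glued points, and $\log|z|$ for all zeros and poles $z\ne0$ of $\sigma$ and of those components $p_x$ of $p$ which are not identically zero. Between consecutive marks, each of these functions is a monomial times $1+O(e^{-\tau})$, where $\tau\ge1$ is the distance to the marks. A corresponding estimate holds for its logarithmic derivative.

Trim a sufficiently large bounded length from the finite ends of each of the resulting intervals, and mark the new ends. On a trimmed interval, and within distance $1$ of it, the $t$-derivative of $\log(p_v^2\sigma)$ is within $\frac14$ of an even integer, which we call the \emph{slope}. On the trimmed interval, the same then holds for $\log\eta$. (If $p_v=0$, the line contains no maximizers, and the estimates involving $p_v$ below are trivial.) Consequently, a maximizer $y$ in \eqref{eq:H} can lie inside a trimmed interval only if $y=z$ and the slope is $0$. A maximizer which is not inside a trimmed interval will be called a \emph{source}.

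On a trimmed interval, $H$ is the maximum of a multiple of $e^{-3t/2}$, a multiple of $e^{3t/2}$, and, if the slope is $0$, the function $\eta$. Mark the at most two points where the leading term changes. Then every interval between consecutive marks in a trimmed interval is of one of two kinds:
\begin{itemize}
\item \emph{flat}: the slope is $0$ and $H=\eta$;
\item \emph{inclined}: $H(z)=H(y)e^{-\frac32\ds(z,y)}$ for one fixed source $y$.
\end{itemize}
For each inclined interval, also mark on its line the $t$-coordinate of its source. Finally, mark $\pm T_0$, where $T_0$ is very large. The intervals between consecutive marks in $[-T_0,T_0]$ are called \emph{stretches}. No constant below depends on $T_0$.

\subsection*{Step 3: pieces}
Let $M$ be a large number, to be fixed after $\delta$. Until Step 6, implied constants do not depend on $M$. In each stretch $[A,B]$ of length $T\ge8M$ we define \emph{wide pieces}.
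\begin{itemize}
\item In a flat stretch, there is one wide piece, $[A+M,B-M]$.
\item In an inclined stretch on which $H$ increases, there are two, obtained by cutting $[A+M,B-M]$ at $A+T/4$. The decreasing case is symmetric and will not be mentioned again.
\end{itemize}
The rest of $[-T_0,T_0]$ has total length $\lesssim M$. Cut it into \emph{narrow pieces} of lengths between $\delta/2$ and $2\delta$, with ends at distance $\gtrsim1$ from the first set of marks.

Apply Lemma \ref{lem:split} to these pieces, with $\eps=1/M$ and with $2R$ in place of $R$. Here $R$ is bounded, but large compared with the degrees of $\sigma$ and $p$. Replace $\sigma$ by $\sum\sigma_j$. The minimum in \eqref{eq:chain} changes by an amount which tends to $0$ as $T_0\to\infty$. By Lemma \ref{lem:limit}, it suffices to realize the modified minimum.

Apply Lemma \ref{lem:gauss} to each $\av{r_\om p^2\sigma_j}$. Each piece yields $2R+1$ modes and one new variable.

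For a narrow piece, $\sigma_j$ is narrow at the center of the piece. We place the new variable $x$ there and normalize it by Lemma \ref{lem:narrow}, so that it satisfies the conditions in (a) and (d) of Theorem \ref{thm:chain}.

For a wide piece $\{a\le\om\le b\}$, we first move the square of an even monomial from $\sigma_j$ to $p^2$, so that Lemma \ref{lem:wide} applies.

The variables $\xi_l$, $u_l$, and those of the narrow pieces are called \emph{narrow variables}. The modes on the short lines and those of the narrow pieces are called \emph{narrow modes}. Write each mode as $r_{\om_i}(\alpha_iv+f_i)^2$, where $f_i$ contains at most three variables and does not contain $v$. Place it at $\log\om_i$ on its line.

Now replace every narrow variable $x$ by $\sqrt{\delta H(x)}\,x$. From its diagonal term we can pay costs at $x$ up to $\frac12\delta H(x)(s/c_x+c_x/s)$. We measure costs at $x$ in units of $s/c_x+c_x/s$. Thus a cost $s/\om_i$ or $\om_i/s$ counts as at most $e^{\ds(i,x)}$.

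We record three estimates. Since \eqref{eq:gauss} preserves the moments in (d), every narrow variable satisfies
\begin{equation}\label{eq:small}
\sum_if_{i,x}^2\,e^{21\ds(i,x)}\le C\delta^3H(x).
\end{equation}
Each line has at most $C/\delta$ narrow variables per unit length, and the glued points are $\delta$-separated. So, for every point $z$,
\begin{equation}\label{eq:count}
\sum_le^{-\frac12\ds(z,\R_l)}\le\frac C\delta,\qquad \sum_{x\text{ narrow}}e^{-\frac12\ds(z,x)}\le\frac C{\delta^2}.
\end{equation}
By \eqref{eq:gauss}, the sum $\sum\alpha_i^2$ over a narrow piece is within a factor $1\pm C\delta$ of the $\Sigma_l^{vv}$-measure of the piece. Hence, summing over the narrow modes on one line,
\begin{equation}\label{eq:mass}
\sum_{\ds(i,z)\le1}\alpha_i^2\le CH(z).
\end{equation}

\subsection*{Step 4: narrow modes}
A narrow mode is \emph{strong} if $|\alpha_i|\ge4\|f_i\|$, and \emph{weak} otherwise. A strong mode, or any fraction of it, can be realized by Lemma \ref{lem:one} with $g=\alpha_iv$. It can also serve as the second mode in Lemma \ref{lem:two}.

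A weak mode will be the first mode in Lemma \ref{lem:two}, with $g=0$ and $\rho_i=20\|f_i\|$. If $\alpha_i=0$, here and in Step 5, we use Lemma \ref{lem:one} instead. All costs are proportional to the fractions of the modes used, and we postpone the choice of pairs to Step 6.

By the Cauchy--Schwarz inequality, \eqref{eq:small}, and \eqref{eq:mass}, the narrow modes cost at most
\begin{equation}\label{eq:cost}
C\sum_i|f_{i,x}|\,(|\alpha_i|+\|f_i\|)\,e^{\ds(i,x)}\le C\delta^{3/2}H(x)
\end{equation}
at a narrow variable $x$. Here we use that $x$ occurs on at most two lines. By Theorem \ref{thm:chain}(a), the terms $\xi_{l-1}\xi_l$ are completed to squares at a cost of at most $C\delta^2H(x)$.

For each narrow variable $x$, choose a maximizer $y(x)$ in \eqref{eq:H} for $z=x$. Let $y$ be one of these points or a source. Then
\begin{equation}\label{eq:supply}
\sum_{j\in\mathcal S(y)}\alpha_j^2\ge\frac15H(y),
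\end{equation}
where $\mathcal S(y)$ is the set of strong modes on the line of $y$ within distance $2$ of $y$.

To see this, suppose first that $y$ is a source. Then $[y-1,y+1]$ lies on a short line or is covered by narrow pieces. Otherwise $y=x$ lies in a trimmed interval of slope $0$. Then one half of $[y-1,y+1]$ is covered by narrow pieces, and this half carries at least $\eta(y)/3$. In both cases, the narrow modes within distance $2$ have $\sum\alpha_i^2\ge H(y)/4$. By \eqref{eq:small}, summed over the narrow variables of that line, the weak ones contribute at most $C\delta^2H(y)$. This proves \eqref{eq:supply}.

A mode $i$ used as the first mode in Lemma \ref{lem:two} will be paired with modes from a set $\mathcal S(y_i)$. We define its \emph{demand} as
$$\Delta_i=|\alpha_i|\,\rho_i\,e^{\ds(i,y_i)}/H(y_i).$$
For a weak narrow mode, take $y_i=y(x)$, where $x$ has the largest coefficient in $f_i$. By \eqref{eq:small}, the modes assigned in this way to one variable $x$ have total demand at most
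\begin{equation}\label{eq:demand1}
C\delta^3\frac{H(x)}{H(y(x))}e^{\ds(x,y(x))}=C\delta^3e^{-\frac12\ds(x,y(x))}.
\end{equation}

\subsection*{Step 5: wide pieces}
Consider a wide piece $\{a\le\om\le b\}$ in a stretch $[A,B]$, and let $u$ be its variable. We attach to it a number $\ell>0$.
\begin{itemize}
\item In a flat stretch, $\sigma_0=1$, and we choose $\ell$ so that $p_v^2=\ell(1+O(e^{-M}))$ near the piece. Then $\ell\asymp H$ on the piece.
\item In an inclined stretch, let $\ell=e^{M}H(A)$ for the lower piece and $\ell=e^{-M}H(B)$ for the upper one.
\end{itemize}

Let $i$ be a mode of the piece, let $\xi$ be $\xi_{l-1}$ or $\xi_l$, and put $\tau=\ds(i,\xi)\ge M-O(1)$. Since $\xi$ lies outside $(A,B)$, we have $\Xi_i\lesssim e^\tau$ and $|\log(\ell/H(\xi))|\le6\tau+O(1)$. The function $p_\xi^2\sigma_0$ is comparable to a monomial near the piece. So Theorem \ref{thm:chain}(d) gives, after the rescaling of $\xi$,
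\begin{equation}\label{eq:xi}
|p_\xi(\om_i)|\sqrt{\sigma_0(\om_i)}\lesssim\sqrt{H(\xi)}\,e^{-21\tau/2}\lesssim\sqrt\ell\,e^{-7\tau}.
\end{equation}
In both cases below we will have $\rho_i\lesssim\sqrt{\ell\,\Xi_i}$. By the bound on $w_i$ in Lemma \ref{lem:wide}, the cost of the mode at $\xi$ is then
\begin{equation}\label{eq:cost2}
2\rho_i|f_{i,\xi}|e^\tau\lesssim\Xi_i\sqrt{\ell H(\xi)}\,e^{-19\tau/2}\lesssim e^{-5M}H(\xi).
\end{equation}

\emph{The flat case.} Here $o(1)$ refers to $M\to\infty$. By \eqref{eq:xi}, $|f_{i,\xi}|\lesssim e^{-7\tau}|\alpha_i|$. Rescale $u$ so that the middle mode satisfies $\|f_0\|=|\alpha_0|$. The scale factor is $(1+o(1))|\kappa_0|\sqrt\ell$. Then
$$\alpha_i^2=(1+o(1))\ell w_i,\qquad |f_{i,u}|=(\theta_i+o(1))|\alpha_i|.$$
By Lemma \ref{lem:flat}, we have $\|f_i\|\le|\alpha_i|$ for all $i$, and we can pay $(1-o(1))\ell(s/b+a/s)$ at $u$.

Realize every mode by Lemma \ref{lem:one} with $g=\alpha_iv$ and $\rho_i=|\alpha_i|$. Use the version with $s/\om_i$ for $i\ge0$, and the one with $\om_i/s$ for $i<0$. By Lemma \ref{lem:flat}, the modes $i\ne0$ together cost at most $(\frac23+o(1))\ell(s/b+a/s)$ at $u$. The middle mode costs
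$$2|f_{0,u}|\sum_\xi|f_{0,\xi}|\,\frac s{\om_0}\lesssim\sum_\xi\ell\,\Xi_0^2\,e^{-7\tau}\,\frac sb=o(1)\,\frac{\ell s}b.$$
So the cost at $u$ can be paid.

\emph{The inclined case.} Normalize $H(B)=1$ for the moment, and write $h=B-t$. On $[A+1,B-1]$ we have $p_v^2\sigma_0\lesssim H=e^{-3h/2}$. If the slope is $j\ge2$, this gives $p_v^2\sigma_0\lesssim e^{-jh}$. If the slope is at most $0$, it gives $p_v^2\sigma_0\lesssim e^{-3T/2}$. In all cases,
\begin{equation}\label{eq:pv}
p_v^2\sigma_0\lesssim\max(e^{-2h},e^{-3T/2}),
\end{equation}
and on each of the two pieces the right-hand side is at most $e^{-M}\ell$.

Replace $u$ by $\sqrt\ell\,u$, and put $\rho_i=|f_{i,u}|$. By Lemma \ref{lem:wide}, \eqref{eq:xi}, and \eqref{eq:pv},
$$\rho_i^2\lesssim\ell\,\Xi_i,\qquad |\alpha_i|+\sum_\xi|f_{i,\xi}|\lesssim e^{-M/2}\rho_i.$$
So the mode can be the first mode in Lemma \ref{lem:two}, with $g=f_{i,u}u$. Let $y_i$ be the source $y$ of the stretch.

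The $t$-coordinate of $y$ is not in $(A,B)$. Hence the frequency $\Omega$ of a partner satisfies either $\Omega\ge\max(b,\om_i)$ or $\Omega\le\min(a,\om_i)$. In the first case, the cost at $u$ is $\lesssim e^{-M/2}\ell\,\Xi_i\om_is/b^2\le e^{-M/2}\ell s/b$. In the second, it is $\lesssim e^{-M/2}\ell a/s$. The amount available at $u$ is $\asymp\ell(s/b+a/s)$, so these costs can be paid.

To estimate the demand, we claim that
$$|\alpha_i|\rho_ie^{h}\lesssim\Xi_i\,e^{h}\sqrt{\ell\,p_v^2\sigma_0}\lesssim e^{-M/2},$$
where all functions are evaluated at $\om_i$. The first inequality follows from Lemma \ref{lem:wide}. For the second there are three cases.
\begin{itemize}
\item On the lower piece, $\Xi_ie^h\lesssim e^{T-M}$ and $\ell p_v^2\sigma_0\lesssim e^{M-3T}$.
\item At a node near an end of the upper piece, $\Xi_i\asymp1$ and $p_v^2\sigma_0\lesssim e^{-2h}$.
\item The upper piece has a node $\om_0\asymp\sqrt{ab}$ only if $\sigma_0=1$. Then the slope is divisible by $4$. At this node $h=3T/8+M/2+O(1)$, so that $p_v^2\sigma_0\lesssim e^{-3T/2}$, while $\Xi_0e^h\lesssim e^{3T/4}$.
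\end{itemize}
This proves the claim. Removing the normalization, we obtain
\begin{equation}\label{eq:demand2}
\Delta_i\lesssim e^{-M/2}\frac{H(B)}{H(y)}e^{\ds(B,y)}=e^{-M/2}e^{-\frac12\ds(B,y)}.
\end{equation}

\subsection*{Step 6: pairing and counting}
Let $\theta_{ij}\ge0$ be the fraction of a mode $i$ which is paired with a part of the strong mode $j\in\mathcal S(y_i)$. By Lemma \ref{lem:two}, we need
\begin{equation}\label{eq:transport}
\sum_j\theta_{ij}=1,\qquad \sum_i8\,\theta_{ij}|\alpha_i|\rho_i\max\Big(\frac{\om_i}{\om_j},\frac{\om_j}{\om_i}\Big)\le\alpha_j^2.
\end{equation}
Take $\theta_{ij}$ proportional to $\alpha_j^2$. By \eqref{eq:supply}, the second sum is at most $C\alpha_j^2\sum\Delta_i$, where the sum is over those $i$ with $j\in\mathcal S(y_i)$. The wide pieces of one line have a bounded number of modes, independently of $M$. So \eqref{eq:demand1}, \eqref{eq:demand2}, and \eqref{eq:count} give
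$$\sum\Delta_i\le C\delta+O(e^{-M/2}).$$

We now fix $\delta$ as a sufficiently small absolute constant, and then $M$ as a sufficiently large one. Then \eqref{eq:transport} is solvable. By \eqref{eq:cost} and \eqref{eq:cost2}, the total cost at each narrow variable $x$ is less than $\frac12\delta H(x)$, for any solution. The total numbers of modes and of variables are $O(n)$.

Choose an extreme point of \eqref{eq:transport}. Its number of nonzero entries is at most the number of constraints, which is $O(n)$. Realize the corresponding pairs by Lemma \ref{lem:two}, and the unused fractions of strong modes by Lemma \ref{lem:one}. Each pair or mode contributes an admissible form of bounded size, with no cost at the port.

After the costs are paid, what remains of each diagonal term is zero or $W(s)x^2$, with $W$ positive real of bounded degree. By Theorem \ref{thm:BD}, this is admissible of bounded size. We have obtained an admissible form of size $O(n)$, and Lemma \ref{lem:double} completes the proof.\qed

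\section{Some remarks}

\subsection{} The admittance of a passive one-port with $N$ capacitors and inductors has degree at most $N$, however many resistors, ideal transformers, and gyrators it contains. By Theorem \ref{thm:main}, a network with at most $C_*(N+1)$ edges has the same admittance. Under the usual analogy, the theorem also applies to mechanical networks of springs, dampers, and inerters without levers \cite{Sm}.

\subsection{} The constant $C_*$ given by the proof is enormous, since Theorem \ref{thm:BD} is applied to functions of large, though bounded, degree. The theorem determines the order of growth and is not a practical design procedure. We do not know the best constant. Our networks are in general not series-parallel.

\subsection{} The restriction to scalar functions is essential. For $s>0$, a Schur complement of a grounded Laplacian matrix is diagonally dominant. Hence even a constant positive definite $2\times2$ matrix need not have a representation \eqref{eq:long} with Laplacian coefficients.

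\begin{thebibliography}{99}

\bibitem{BKV} J. A. Ball and D. S. Kaliuzhnyi-Verbovetskyi, Rational Cayley inner Herglotz--Agler functions: positive-kernel decompositions and transfer-function realizations, \emph{Linear Algebra Appl.} 456 (2014), 138--156.

\bibitem{Bes} M. F. Bessmertny\u{\i}, On realizations of rational matrix functions of several complex variables, \emph{Oper. Theory Adv. Appl.} 134 (2002), 157--185.

\bibitem{BD} R. Bott and R. J. Duffin, Impedance synthesis without use of transformers, \emph{J. Appl. Phys.} 20 (1949), 816.

\bibitem{Br} O. Brune, Synthesis of a finite two-terminal network whose driving-point impedance is a prescribed function of frequency, \emph{J. Math. and Phys.} 10 (1931), 191--236.

\bibitem{D} S. Darlington, Synthesis of reactance 4-poles which produce prescribed insertion loss characteristics, \emph{J. Math. and Phys.} 18 (1939), 257--353.

\bibitem{G} K. D. Gremban, \emph{Combinatorial preconditioners for sparse, symmetric, diagonally dominant linear systems}, Ph.D. thesis, Carnegie Mellon University, 1996.

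\bibitem{H} T. H. Hughes, Why RLC realizations of certain impedances need many more energy storage elements than expected, \emph{IEEE Trans. Automat. Control} 62 (2017), 4333--4346.

\bibitem{HS} T. H. Hughes and M. C. Smith, On the minimality and uniqueness of the Bott--Duffin realization procedure, \emph{IEEE Trans. Automat. Control} 59 (2014), 1858--1873.

\bibitem{JTW} W. B. Jones, W. J. Thron, and H. Waadeland, A strong Stieltjes moment problem, \emph{Trans. Amer. Math. Soc.} 261 (1980), 503--528.

\bibitem{K} R. Kalman, Old and new directions of research in system theory, in \emph{Perspectives in Mathematical System Theory, Control, and Signal Processing}, Springer, 2010, 3--13.

\bibitem{KL} M. G. Kre\u{\i}n and H. Langer, \"Uber einige Fortsetzungsprobleme, die eng mit der Theorie hermitescher Operatoren im Raume $\Pi_\kappa$ zusammenh\"angen. I, \emph{Math. Nachr.} 77 (1977), 187--236.

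\bibitem{M} F. Miyata, A new system of two-terminal synthesis, \emph{IRE Trans. Circuit Theory} 2 (1955), 297--302.

\bibitem{Sm} M. C. Smith, Synthesis of mechanical networks: the inerter, \emph{IEEE Trans. Automat. Control} 47 (2002), 1648--1662.

\bibitem{Sz} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., 1975.

\end{thebibliography}

\end{document}
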